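# Randomized Rounding without the Logarithm: Routing in Undirected Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a fractional multicommodity flow in an undirected graph with $m$ edges can be rounded to one path per commodity so that each edge load grows by a factor of $1+\epsilon$, plus an additive $(\log\log m/\epsilon)^{O(1)}$ times the largest demand. Standard randomized rounding needs an additive term logarithmic in $m$. Our algorithm runs in randomized polynomial time and gives an asymptotic approximation scheme for undirected congestion minimization. Under a standard complexity assumption, the dependence on $m$ is optimal up to the exponent.

## 1 Introduction

**Randomized Rounding:** Raghavan and Thompson [24] send each commodity along a path drawn at random from its fractional flow. With unit demands and $m$ edges, an edge of fractional load $x$ receives at most $(1+\epsilon)x+O(\epsilon^{-1}\log m)$ paths. Young [28] showed how to find integer packings of comparable quality without first solving the linear program. In both cases the relative error is $\epsilon$ only when capacities exceed demands by a factor of about $\epsilon^{-2}\log m$.

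A nearly logarithmic loss is unavoidable for general packing problems, and even for routing in directed graphs [7]. Whether it is needed in undirected graphs is a long-standing question. We show that it is not, even when the rounding must be nearly lossless.

**Problem Definitions:** We are given an undirected graph with $m\ge16$ edges and commodities $(s_i,t_i,d_i)$. A *fractional routing* sends $d_i$ units of flow from $s_i$ to $t_i$ for each $i$. An *unsplittable routing* uses one path per commodity. The *load* of an edge is the total flow on it.

**Theorem 1.** *There are a constant $C$ and a randomized polynomial-time algorithm that, given $\epsilon\in(0,1]$ and a fractional routing with loads $x_e$, finds an unsplittable routing in which each edge $e$ has load at most*
$$(1+\epsilon)\,x_e+C\left(\frac{\log\log m}{\epsilon}\right)^{C}d_e .$$
*Here $d_e$ is the largest demand whose fractional flow uses $e$, or $0$ if there is none.*

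**Quality of Solutions:** With unit demands and capacities, the algorithm achieves congestion $(1+\epsilon)\mathrm{OPT}+(\log\log m/\epsilon)^{O(1)}$. It is therefore a $(1+\epsilon)$-approximation once OPT exceeds $(\log\log m/\epsilon)^{O(1)}$.

With general capacities $u_e$, guess the optimal relative congestion $z$ and forbid commodity $i$ on edges with $d_i>zu_e$. Theorem 1 then also gives a $(\log\log m)^{O(1)}$-approximation for every instance.

| | additive error, given a factor of $1+\epsilon$ |
|---|---|
| randomized rounding [24] | $O(\epsilon^{-1}\log m)$ |
| this paper | $(\log\log m/\epsilon)^{O(1)}$ |
| lower bound [2], unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\mathrm{polylog}\,n})$ | $\Omega(\log\log m/\log\log\log m)$ |

**Flavor of the Algorithm:** The problem reduces to *halving*: each demand has two paths, and we want a routing with about half of their total load. If the paths were short, the local lemma would suffice.

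We therefore build a *repair network* (§5) that can carry a sparse set of extra connections, called jumps. It wastes capacity, but it is used by only a small fraction of the traffic. With jumps we cut and re-pair the paths so that each random choice affects few constraints (§6). In highly connected regions we cannot do this. There we let a few constraints fail and jump over them.

## 2 Related Work

The best published approximation ratio for congestion minimization in general undirected graphs is the $O(\log m/\log\log m)$ of [24]. Super-constant hardness is due to Andrews and Zhang [3] and was sharpened in [2].

Better rounding is known for short paths [19, 27], for a single source [11], and for special graph classes such as series-parallel [6] and outerplanar graphs [4]. Routing only a polylogarithmic fraction of the demands is possible with congestion $\mathrm{poly}(\log\log m)$ [1], constant congestion [8], and congestion 2 [9].

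We borrow several ideas.

- Contracting well-linked clusters so as to minimize the number of remaining edges comes from Andrews [1] and Chuzhoy [8].
- Playing each round of a cut-matching game [18] in its own random subgraph is due to Rao and Zhou [25].
- Lemma 4.2 is a variant of that game with the entropy potential of [17]. Its consequence that the integer flow-cut gap is polylogarithmic in the number of demands is attributed in [6] to Chekuri, Khanna and Shepherd.
- Repeated halving is standard in discrepancy theory [21].
- The alternative between spreading traffic and finding a path-like structure is similar in spirit to [5].

## 3 Introductory Example: A Corridor

This section is informal and is not used later. Consider a long corridor of parallel tracks with frequent rungs. If both paths of a demand run along the corridor, we can occasionally let the demand jump from one path to the other. Its single choice then becomes many independent local choices.

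This fails if the first path is one long edge that bypasses the corridor. The choice then affects the whole corridor. But many demands share that edge, and their second paths all have nearly the same ends. We detach these second paths and pair them with each other. Each new pair supplies one route along the corridor, and its choice can be made local.

Any demand that declines the long edge may borrow any of these routes. The original choices now matter only through a count. The few demands left without a route use the repair network.

## 4 Tools

Until §7, demands are pairs of vertices and have unit size. *Congestion* is the largest number of times an edge is traversed. We write $\delta(X)$ for the set of edges leaving $X$. A *port* is an end of an edge. Demands satisfy the *cut condition with $z$* if each set $X$ separates at most $z|\delta(X)|$ of them.

Let $N$ be a sufficiently large bound on the size of the graph, and put
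$$\lambda=\lceil\log N\rceil,\qquad K=\lambda^{100},\qquad \kappa=\lceil\log K\rceil=\Theta(\log\log N).$$
"W.h.p." means with probability $1-N^{-c}$ for any desired constant $c$.

**Known Results:**

- **(F1)** If $q$ demands satisfy the cut condition with $z$, they have a fractional routing of congestion $O(z\log q)$. Sparsest cut with $q$ terminals can be approximated within $O(\log q)$ [20].
- **(F2)** For an $n$-vertex graph one can compute a rooted tree of depth $O(\log n)$ whose leaves are the vertices, with the following property. If the set $S$ of leaves below each tree edge separates at most $z|\delta(S)|$ demands, then the cut condition holds with $O(z\log^4n)$ [23, 14].
- **(F3)** An $n$-vertex graph has $n^{O(a)}$ cuts of size at most $a$ times the minimum [16].
- **(F4)** Suppose indicators are functions of independent variables, and each variable affects at most $d$ of them. Then their sum obeys the Chernoff bounds with the exponent divided by $d$ [12].
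- **(F5)** Suppose each bad event has probability at most $1/(4d)$ and shares variables with at most $d$ bad events, itself included. Then the Moser–Tardos algorithm avoids them all in expected polynomial time [22]. An event $B$ that shares variables with at most $jd$ bad events holds in the output with probability at most $2^j\Pr[B]$ [13].
- **(F6)** In a finite product space, the probability that $B_1,\dots,B_j$ hold and are certified by disjoint sets of variables is at most $\prod_i\Pr[B_i]$ [26].

**Lemma 4.1** (cf. [19, 27]). *A fractional routing of congestion $z\in[1,\lambda]$ on paths of $\lambda^{O(1)}$ edges can be rounded to congestion $O(z+\kappa)$.*

*Proof.* Sample $\Theta(\lambda)$ paths per demand. W.h.p. each edge lies on $O(z\lambda)$ of them. Now choose one sampled path per demand at random. Each overload event shares variables with $\lambda^{O(1)}$ others, so (F5) applies. ∎

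**Lemma 4.2.** *Regard the ends of $q$ demands as distinct tokens. In a round, we orient some of the demands, and an adversary returns a perfect matching between their tails and heads. In $O(\log^3q)$ rounds we can ensure that the union of the matchings carries a fractional routing of the demands with congestion 2, on paths of $O(\log^2q)$ edges.*

*Proof.* It suffices to route half of the demands in $O(\log^2q)$ rounds and then start afresh with the others.

Give each token $u$ a distribution $p_u$ on tokens, initially concentrated at $u$. For each matched pair $uv$, replace both $p_u$ and $p_v$ by their average. Then $p_u$ is the endpoint distribution of a walk from $u$ that takes the matchings in reverse order and crosses each available edge with probability $1/2$. If every token starts one such walk, each matching edge has expected load 1.

Call a demand $st$ *close* if $\sum_w\min(p_s(w),p_t(w))\ge1/2$. Joining the walks from $s$ and $t$ at common endpoints routes all close demands with congestion 2.

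Suppose more than half of the demands are not close. Each of these has $\|\sqrt{p_s}-\sqrt{p_t}\|_2\ge1/2$. Let $a_u$ be the inner product of $\sqrt{p_u}$ with a standard Gaussian vector. With constant probability the following two conditions hold, and we resample until they do:

- $\sum|a_s-a_t|=\Omega(q)$, summed over the demands that are not close;
- $|a_u-a_v|=O(\sqrt{\log q})\,\|\sqrt{p_u}-\sqrt{p_v}\|_2$ for all $u,v$.

Orient each such demand toward its smaller $a$-value. Whatever matching is returned, $\sum_{uv}(a_u-a_v)=\Omega(q)$. By Cauchy–Schwarz, $\sum_{uv}\|\sqrt{p_u}-\sqrt{p_v}\|_2^2=\Omega(q/\log q)$.

Relative entropy dominates squared Hellinger distance, so averaging raises the total entropy of the $p_u$ by $\Omega(q/\log q)$. The total is $O(q\log q)$, so there are $O(\log^2q)$ rounds. ∎

If the demands satisfy the cut condition with an integer $z$, then each round has an integral flow of congestion $z$ from tails to heads. Any such flow supplies a matching.

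**Linked Sets:** A connected set $Y$ is *$\gamma$-linked* if every partition $(X,X')$ of $Y$ has
$$|E(X,X')|\ge\gamma\min\big(|\delta(X)\cap\delta(Y)|,\ |\delta(X')\cap\delta(Y)|\big).$$
A *boundary demand of load $z$* is a set of demands between the ports in $Y$ of edges of $\delta(Y)$ that uses each port at most $z$ times.

**Lemma 4.3** (cf. [23, 8]). *There is an $\alpha=\Theta(\kappa^{-2})$ with the following property. For $\gamma\le\alpha$, any set with $z\le K^4$ boundary edges can be split into $\gamma$-linked sets, each with at most $z$ boundary edges, by cutting at most $(\gamma/\alpha)z/200$ edges. In particular, their boundary sizes sum to at most $2z$.*

*Proof.* While some piece is not certified to be linked, split it along a cut of sparsity $O(\gamma\kappa)$, using (F1). No boundary grows. Charge the cut to the boundary ports on the side that has fewer of them. That side's new boundary is at most $2/3$ of the old one. So each port, old or new, is charged $O(\gamma\kappa^2)$ in total. ∎

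**Lemma 4.4.** *In a $\gamma$-linked set with at most $K^4$ boundary edges, a boundary demand of load $z\le K$ can be routed inside the set with congestion $O(z\kappa^4/\gamma)$.*

*Proof.* The cut condition holds with $z/\gamma$. Apply Lemma 4.2, and then standard randomized rounding in the union of the matchings, which has $K^{O(1)}$ edges. ∎

## 5 The Repair Network

A *hierarchy* is a rooted tree of vertex sets, called *clusters*. The root is the whole vertex set, and the leaves are singletons. Every other cluster $Y$ is partitioned by its children, possibly trivially. We call this partition the *step* at $Y$. The edges joining different children are the *items* of the step, so every edge is an item of exactly one step.

Some clusters, including the root, are *stations*. Each step has one of three types.

- A **small** step has $K^{O(1)}$ items.
- In a **line** step, each child has an integer position. An item *spans* the gaps between the positions of its two ends. There is a number $M_Y\ge|\delta(Y)|$ such that at most $M_Y$ items span any gap.
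- In a **thick** step, the children are stations with at most $K$ boundary edges. The ports of the items are partitioned into *patches* of size $\Theta(\lambda^9)$. Each port and each child is placed at a node of a rooted tree $T_Y$ of depth $O(\lambda)$. Each tree edge $t$ has a weight $w_t\ge\lambda^{98}$. At most $2w_t$ ports are *unusual* for $t$, meaning that $t$ separates the port from its child or from the other port of its item.

A *jump* is a demand between two ports, assigned to a station or to a step. A family of jumps is *$y$-light* if the following conditions hold.

1. The jumps of each station form a boundary demand of load $y$.
2. The jumps of each line step $Y$ join ports of its items. Each port is used at most $y$ times, and each gap is crossed at most $yM_Y$ times.
3. The jumps of each thick step join ports of its items. Each patch contains at most two ends, and each tree edge $t$ separates at most $w_t/\lambda^{17}$ jumps.

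Small steps have no jumps.

**Theorem 2.** *Let $G$ be connected, with at most $N$ edges and maximum degree $\Delta=O(1)$, and let $1\le y\le\lambda$. After subdividing some edges, we can build in randomized polynomial time a hierarchy with the following properties.*

*(a) Each root-to-leaf path has $O(\lambda)$ stations, and only $\kappa^{O(1)}$ consecutive steps without a station.*

*(b) W.h.p., every $y$-light family of jumps can be routed in randomized polynomial time with congestion $y\kappa^{O(1)}$.*

Throughout this section $k=K^3$, and $R=\Theta(\kappa^4/\alpha)$ is fixed in §5.3.

### 5.1 Line Steps

A flow is *taut* if the vertices are arranged in consecutive layers such that:

- each edge inside a layer carries at most 1 unit;
- each edge between layers carries between 1 and $R$ units toward the later layer.

**Lemma 5.1.** *Let $Z$ be $\alpha$-linked with $|\delta(Z)|\le k-2K^2$. Suppose $G[Z]$ has a taut flow that is conserved except at vertices incident to $\delta(Z)$, and that sends at most $K^2$ units across each gap between layers.*

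*Then $O(\kappa)$ levels of small and line steps refine $Z$ into $\alpha$-linked sets, each inside one layer and with at most $|\delta(Z)|+2K^2$ boundary edges. The $y$-light jumps of each line step can be routed inside its cluster with congestion $y\kappa^{O(1)}$.*

*Proof.* Use Lemma 4.3 to split each layer into $\alpha$-linked *atoms*. These will be the final sets. Subdivide edges so that each joins equal or consecutive layers, and make the new vertices atoms as well.

Let $\Gamma$ be $G[Z]$ with the atoms contracted. From here on, boundaries and linkedness refer to $\Gamma$. At most $k$ edges cross a gap or lie inside a layer, so each layer meets at most $3k$ edges. Put $\alpha'=\alpha/R$. For a node set $Y$, let $F(Y)$ be the largest flow across a gap on edges inside $Y$.

Let $Y$ be $\alpha'$-linked with $|\delta(Y)|\le6k$ and $F(Y)\ge1$. We refine it in three levels into $\alpha'$-linked sets with at most $6k$ boundary edges and $F$-value at most $\frac34F(Y)$. Starting from all of $\Gamma$, after $O(\kappa)$ repetitions every set lies in one layer. A small step then splits it into atoms.

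*Stretches.* Call a layer *special* if it contains an end in $Y$ of an edge of $\delta(Y)$, or an atom incident in $G$ to $\delta(Z)$. There are at most $7k$ special layers. Split the part of $Y$ in each of them into $\alpha'$-linked pieces.

A *stretch* is a nonempty part of $Y$ lying in a maximal interval of non-special layers. Flow is conserved in a stretch. So the same amount $F$, with $1\le F\le F(Y)$, crosses each gap in or next to it, on at most $F$ edges.

*Windows.* A *window* is the part of a stretch in an interval of layers. It has at most $2F$ boundary edges. Lemma 4.3 splits it into $\alpha'$-linked pieces by cutting edges that carry at most $F/100$ in total.

Call a piece a *giant* if at least $2F/3$ enters it from the layer preceding the window. At most $(2/3+1/100)F$ enters any other piece, and this bounds its $F$-value.

Scan the stretch, ending each window at the first layer for which it has a giant. The last window may have none, in which case we just keep its pieces. Let $Y'$ be the union of the windows with giants, and let $U$ be $Y'$ minus the giants.

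At most $0.35F$ enters the non-giant part of such a window. Hence $F(U)\le0.35F$. Also, the edges joining two consecutive giants carry at least $(2/3-0.35)F\ge F/4$, so there are at least $F/(4R)$ of them.

Each giant is refined by a small step. Intersect it with the last layer of its window and with the pieces of the window that omits this layer. That shorter window has no giant. Then apply Lemma 4.3 to the intersections. The resulting sets have $F$-value at most $3F/4$, boundary at most $4k$ each, and total boundary $O(k)$.

*The rest.* We maintain a partition of $U$ into $\alpha'$-linked parts with at most $6k$ boundary edges each, starting from single nodes. For a union $X$ of parts, let $\mathrm{vol}(X)$ be the sum of their boundary sizes.

Any such $X$ can be repartitioned to have volume at most $6|\delta(X)|$. Sweep through the layers, closing a slice of $X$ as soon as it meets $k$ edges of $\delta(X)$. Each slice has at most $6k$ boundary edges, and the slice boundaries sum to at most $3|\delta(X)|$. Now apply Lemma 4.3 to each slice.

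Use a minimum cut computation to find an $X$ maximizing $\mathrm{vol}(X)-12|E(X,Y'\setminus X)|$. If $\mathrm{vol}(X)>6|\delta(X)|$, repartition $X$ and repeat. This lowers the total volume, so it ends.

At the end, $|E(X,Y'\setminus X)|\le|\delta(X)\cap\delta(Y')|\le2F$, and so $\mathrm{vol}(X)\le24F$. Put $Y''=Y'\setminus X$. By the maximality of $X$, every union $X'$ of the remaining parts satisfies
$$\mathrm{vol}(X')\le12\,|E(X',Y''\setminus X')|.\tag{1}$$

The step at $Y$ is small. Its children are the sets $Y''$, the parts of the sets $X$, and the pieces of the special layers and of the windows without giants. Their boundaries total $O(k^2)$.

The step at $Y''$ is a line step. Its children are the giants and the remaining parts of $U$. The position of a child is the median layer of its boundary ports.

An item that spans a gap either crosses that gap itself, or has a port on the minority side of its child. By linkedness, a child has at most $1/\alpha'$ minority ports for each of its internal edges crossing the gap. So at most $F/\alpha'$ items span the gap. Since $|\delta(Y'')|\le4F$, we may take $M=4F/\alpha'$.

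*Routing.* Contract the children of $Y''$. By (1), an integral flow of congestion $O(y)$ moves all ends of jumps to giants. The moved jumps cross each gap $O(yM)$ times. Send them from giant to giant, spread evenly over the $F/(4R)$ connecting edges.

The congestion on items is $O(yR/\alpha')$. What remains is a boundary demand of that load in each child. Apply Lemma 4.4, first in $\Gamma$ and then in the atoms. ∎

### 5.2 Thick Steps

**Lemma 5.2.** *Let $Z$ be $\alpha$-linked, with $|Z|>1$ and $|\delta(Z)|\le2k$. Then $Z$ has a small or thick step whose children are $\alpha$-linked proper subsets with at most $K$ boundary edges. In the thick case, w.h.p., light jumps can be routed inside $Z$ with congestion $\kappa^{O(1)}$.*

*Proof.* Maintain such a partition, starting from singletons. Form a bounded-degree graph $Q$ whose vertices are the ports of the items. Its edges are the items, together with a graph of edge expansion at least 1 on the ports of each child. Put $h=5/\alpha$. We may assume that every cut of $Q$ that we examine satisfies
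$$|\delta_Q(X)|\ge\min(K,|X|,|\bar X|)/h.\tag{2}$$

To see this, suppose a cut with $w$ edges violates (2). Move each child to the side holding most of its ports. This moves at most $w$ ports and leaves at most $w$ items cut. Since $Z$ is linked, one side $Z'$ has $|\delta_G(Z')|\le2w/\alpha\le K$. Yet $Z'$ has more than $4w/\alpha$ ports. Repartitioning $Z'$ by Lemma 4.3 therefore reduces the number of items, and we restart.

If $Q$ has at most $2K$ vertices, the step is small. Otherwise put $s=\lambda^9$, and use a spanning tree to partition $Q$ into connected patches of size $\Theta(s)$.

*Hubs.* A *core* is a set of at least $K$ vertices that induces edge expansion at least $\lambda^{-4}$. By repeated sparse cuts, any set $X$ splits into pieces of that expansion, with $O(|X|/\lambda^2)\le|X|/(4h)$ edges cut. If no piece is a core, summing (2) over the pieces gives $|\delta_Q(X)|\ge|X|/(2h)$.

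So we can add disjoint cores until this last inequality holds for all sets $X$ outside the cores. A maximum flow computation finds a violating $X$ if there is one. Partition each core into connected *sectors* of size $\Theta(s)$.

Spread one unit of supply evenly over each patch. The supply outside the cores can be sent to them with congestion at most $2h/s\le1$. Each sector then holds $O(h)$ units, and each core holds $\Omega(K/s)$.

By integrality of flows, there are edge-disjoint paths, one from each patch to a sector, that respect the same bounds. A *hub* is the union of the patches whose paths end in one core. It has $\Omega(K)$ vertices.

Demands inside hubs with at most $z$ ends per patch can be routed with congestion $O(zh+\kappa)$, as follows. Move each end within its patch and along the patch's path. Then spread it evenly over its sector, which leaves $O(zh/s)$ per vertex. Lazy random walks in a core mix in $O(\lambda^9)=O(s)$ steps. They complete a fractional routing of congestion $O(zh)$ on short paths, and Lemma 4.1 rounds it.

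*The tree.* Contract the hubs. By (2), every cut of the resulting graph has $\Omega(K/h)\ge\lambda^{98}$ edges. Let $T_Z$ be its tree from (F2), and let $w_t$ be the size of the cut defined by $t$.

Place each port at its hub, and each child at a centroid of its ports. A child's minority ports for $t$ are no more numerous than the cut edges of its expander. Hence at most $2w_t$ ports are unusual for $t$.

*Routing.* Let $r=O(\lambda^3)$ bound the number of rounds in Lemma 4.2, and let $\rho=\Theta(1/(rs))=\Theta(\lambda^{-12})$. Independently give each edge between hubs at most one of $r$ colors, each with probability $\rho$. Keep a colored edge if no other colored edge touches either of its patches.

For a suitable constant in $\rho$, an edge is kept with a given color with probability at least $\rho/2$. Each random choice affects $O(s)$ of these events. By (F3) and (F4), w.h.p. every color keeps a $\rho/4$ fraction of every cut between hubs.

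By (F2), light jumps satisfy the cut condition between hubs with $O(\lambda^{-13})$. So they satisfy it with 1 in each color. Play round $j$ of Lemma 4.2 in color $j$, and round the resulting fractional routing by Lemma 4.1.

Each kept edge is used $O(\kappa)$ times. So the hops that remain inside hubs have $O(\kappa)$ ends per patch, and we route them as above. Finally, Lemma 4.4 realizes the passages through the children. ∎

### 5.3 Proof of Theorem 2

We describe one *phase*, which refines a station $Y$ into the next stations. Inductively, $Y$ is $\alpha$-linked and $|\delta(Y)|\le K$. Let $y^*=y\kappa^{O(1)}$ be large enough for the last paragraph of the proof.

**Construction:** Put $y^*$ terminals at each boundary port of $Y$, and let $H$ be a bounded-degree expander on the terminals. The edges of $H$, viewed as demands, satisfy the cut condition in $G[Y]$ with some $z=O(y^*/\alpha)$. Take $z$ to be a multiple of $R$.

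Apply Lemma 4.2 to these demands. In each of the $O(\kappa^3)$ rounds, use an integral minimum-cost flow with edge capacity $z$ and edge cost $\max(0,|f_e|-z/R)$. Order the vertices into layers by optimal dual potentials. By complementary slackness, the flow is taut after scaling by $R/z$. It then sends $O(KR)\le K^2$ units across each gap.

Any boundary demand of load $y^*$ is a matching on the terminals. By (F1) and randomized rounding, it can be routed using each path of these flows $O(\kappa)$ times. Its congestion is $O(\kappa^4y^*/\alpha)$.

On edges that lie inside a layer for *every* flow, this bound is smaller by a factor of $R$. We choose $R=\Theta(\kappa^4/\alpha)$ so that it is at most $y^*/(4\Delta)$ there.

Apply Lemma 5.1 to $Y$ with the first flow, then to each resulting set with the second flow, and so on. Boundaries stay below $k-2K^2$. The subdivision vertices become singletons, so the graph stays polynomial in size.

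For each resulting non-singleton set $Z$, compute the partition of Lemma 5.2. If a child has more than $|Z|/2$ vertices, descend into it and repeat. Let $Z^*$ be the set at which this stops.

A small step splits $Z$ into $Z^*$ and $\alpha$-linked pieces of $Z\setminus Z^*$. Apply Lemma 5.2 to each non-singleton among these, using the partition already found for $Z^*$. The resulting sets are the next stations. Each is a singleton or has at most $|Y|/2$ vertices. This proves (a).

**Routing:** We proceed phase by phase. The invariant is that, on reaching a station $Y$, the walks built so far have congestion at most $y^*/(2\Delta)$ inside $Y$.

The maximal nontrivial pieces of these walks inside $Y$ begin and end at vertices incident to $\delta(Y)$. At most $y^*/2$ of them end at any one vertex. Together with the jumps of the station $Y$, they form a boundary demand of load $y^*$. Reroute all of them through $H$.

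Then route the jumps of this phase's steps by Lemmas 5.1 and 5.2. They add congestion $y\kappa^{O(1)}$, where the bound does not depend on $y^*$. We choose $y^*$ so that this is at most $y^*/(4\Delta)$.

Inside each next station the total is at most $y^*/(2\Delta)$, which restores the invariant. The other edges of $Y$ are never touched again, and they have congestion $O(\kappa^4y^*/\alpha)$. ∎

## 6 Halving

**Theorem 3.** *For $\epsilon\in(0,1]$ there is an $x=(\kappa/\epsilon)^{O(1)}$ such that the following holds, provided $x\le\lambda$. Let $G$ be connected, with at most $N$ edges and maximum degree at most 5. Suppose each demand is given two simple paths, its* lanes, *and each edge lies on at most $x$ lanes. Then w.h.p. we can route all demands with congestion $(\frac12+\epsilon)x$ in polynomial time.*

Let $\theta=\epsilon/\kappa^{O(1)}$ be sufficiently small, with $J=1/\theta$ an integer. Let $L$ be the bound of Lemma 6.3, which depends only on $N$ and $\theta$. With sufficiently large constants, put
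$$\ell=\Theta(\lambda/\theta^2),\quad g=\Theta(\theta^{-2}\log(LK)),\quad b=2(J+2)g/\theta,\quad x=b/\theta^3,\quad y=\Theta(\theta x).$$
Figure 1 gives the outline.

> **Halve**
> 1. Build the hierarchy of Theorem 2 with parameter $y$.
> 2. Shortcut the lanes, form their chains, and mark them (§6.1).
> 3. Cut and re-pair the lanes, creating coins (§6.2).
> 4. Toss the coins using the local lemma, and remove some segments (§6.3).
> 5. Assemble the walks and route their jumps (§6.4).
>
> Figure 1: Algorithm for halving.

### 6.1 Preparing the Lanes

A *visit* to a cluster $Y$ is a maximal part of a lane that stays in $Y$. We will insert jumps into the lanes. Such a jump counts as staying in $Y$ when its step is at or below $Y$.

**Shortcuts:** Process the thick steps from the bottom up. For a thick step $Y$, list the ports of items along each visit to $Y$. Cut the list into sets of $\lambda^{20}$ consecutive ports, ignoring the remainder.

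Each such set meets $\Omega(\lambda^{11})$ patches, and each patch meets $O(\lambda^{10})$ such sets. By Hall's theorem we can choose one *portal* in each set, all in distinct patches.

A *segment* is the part of a visit between consecutive portals. It has $O(\lambda^{20})$ ports, as do the parts before the first portal and after the last. Its *trace* is the smallest subtree of $T_Y$ containing its ports and their children. If the trace contains a tree edge $t$, then the segment has a port that is unusual for $t$. So at most $4xw_t$ traces contain $t$.

Give each segment the labels *in* and *out* independently, each with probability $\lambda^{-19}$. Walk along each lane, keeping the segments reached. At an *out* segment, look for the last later *in* segment whose trace shares a node with its own. If there is one, replace everything strictly between the two by a jump of the step $Y$, called a *shortcut*.

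A shortcut keeps or deletes entire visits to each thick cluster processed earlier. So it does not disturb their remaining segments.

**Lemma 6.1.** *W.h.p., each tree edge $t$ separates at most $16w_t/\lambda^{18}$ shortcuts. Also, each lane keeps at most $D=O(\lambda^{20})$ segments whose traces contain any given node.*

*Proof.* If $t$ separates the ends of a shortcut, then one of its two labeled segments has $t$ in its trace. The first claim follows from a Chernoff bound on the number of such labels.

Now fix a lane and a node, and consider only the segments whose traces contain that node. W.h.p., only $O(\lambda^{20})$ of them follow the last *in* segment among them. The *out* labels can be revealed as the walk proceeds. So w.h.p. one of the first $O(\lambda^{20})$ kept segments is an *out* segment. The walk then continues at or beyond that last *in* segment. ∎

**Chains:** Fix a line step $Y$, and let $W$ be a part of a lane in $Y$ that contains an item. The *chain* of $W$ consists of its first item, its last item, and the following *inner* items.

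Suppose the part of $W$ strictly between the first and last items goes from position $a$ to position $a'$. For each gap between $a$ and $a'$, take the last item of that part that spans the gap. The gaps for which a given item is taken form its *block*. The blocks are intervals, and they occur along the lane in order from $a$ to $a'$.

The part of the lane between two consecutive items of a chain is a *bump*, and these two items are its *flanks*. The gaps between the two ends of a bump are spanned by its flanks. Indeed, at the position where two blocks abut, the earlier item has reached or passed that position, and the later item starts at or before it. The first and last bumps are similar.

We form the chain of every visit to $Y$, and recursively the chain of every bump that contains an item. Each item of a lane then lies in exactly one chain.

**Marks:** Give each edge $x$ slots, assign its lanes to distinct slots, and mark $\theta x$ random slots. Do this independently for each edge. Two inner items of different chains *meet* if their blocks share a gap.

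**Lemma 6.2.** *The following hold w.h.p.*

*(a) Any $\ell$ consecutive inner items of a chain include a marked one.*

*(b) Fix two chains and a starting gap. Scan the gaps rightward, greedily picking disjoint pairs of meeting items. If $\ell$ pairs are picked, then one of the first $\ell$ has both items marked.*

*Proof.* In (a), the items are distinct edges. In (b), at least $\ell/3$ of the pairs use disjoint sets of edges, and each is doubly marked with probability at least $\theta^2/2$. Take a union bound over polynomially many cases. ∎

### 6.2 Construction

A *coin* owns two *strands*, which are parts of lanes. When tossed, it picks one of its strands uniformly, and independently picks a *deadline* uniformly from $\{1,\dots,J\}$. We create all coins before tossing any.

Sweep the hierarchy from the top. A demand receives its coins at the lowest cluster to which both of its lanes are single visits. At a small or thick step it receives one coin, whose strands are its two lanes. Line steps are treated in Rule 3 below.

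Each strand is *explored*, starting with *age* 0. Exploring a part at a step *claims* its items for the coin, and then explores its visits to the children. At a line step this is done chain by chain, descending into the bumps. There are three further provisions.

- **Checkpoints.** A *checkpoint* is a visit to a station that contains no end of the lane, or a bump that contains an item. Its age is one more than that of the part enclosing it. A checkpoint of age $J$ is not explored.
- **Shadows.** At line steps some parts, called *shadows*, are carved out and are not explored for this coin.
- **Loose objects.** A claimed item, checkpoint or shadow is *loose* if the exploration found it inside a segment. It is then attached to the innermost such segment. Otherwise it is *firm*.

Fix a line step $Y$. A *run* is a set of consecutive inner items of a chain. An edge on a lane can *host* a run if it spans all the blocks of the run. For this purpose, edges of $\delta(Y)$ span all gaps.

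To *carve* a run of more than $2\ell$ items, take its first and last marked items. The part of the lane strictly between them becomes a shadow. Its *interval* is the union of the blocks in between. Shorter runs are left alone. In either case at most $2\ell$ items of the run remain.

**Rule 1 (visits).** For a visit to $Y$ explored from above, carve the run of all inner items of its chain. The host is an edge of $\delta(Y)$ at which the visit starts or ends. If the visit is an entire lane, use such an edge on the demand's other lane.

**Rule 2 (bumps).** The blocks in the chain of an explored bump are spanned by four items: its two flanks and its own first and last items. Apart from $O(1)$ items, its inner items thus form at most four runs with these hosts. Carve them.

**Rule 3 (pairs).** The input is two parts of lanes whose chains cover an interval $I$ of gaps in the same direction. Call an inner item *central* if its block meets $I$.

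Choose a maximal sequence of *junctions*. A junction is a pair of marked items, one from each chain, that meet in a gap of $I$. The sequence must advance strictly along both chains. Delete the items of the junctions. This cuts both parts into the same number of pieces, and each two corresponding pieces become the strands of a new coin.

For each central item, deleted or not, consider the central items of the other chain whose blocks lie inside its block. They form a run, or two runs if a junction interrupts it. Carve these, with the given item as host.

A demand that receives its coins at $Y$ applies this rule to its two lanes. The interval $I$ consists of the gaps between the ends of the demand that are not spanned by the first or last item of either lane. The blocks of all non-central inner items are spanned by those four items. We carve them as in Rule 2.

**Rule 4 (batches).** Whenever $\theta x$ unprocessed shadows of $Y$ have their hosts on the same edge, they form a *batch*. Sort the batch by the left ends of the intervals into $1/\theta$ equal columns. Sort each column by right ends into $1/\theta$ *cells*. Each cell has $b$ shadows.

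Let $I$ be the intersection of the intervals in a cell. If $I$ is nonempty, orient the shadows from left to right and pair them arbitrarily.

Trim each shadow to the part strictly between two marked items: the last whose block lies left of $I$, and the first whose block lies right of $I$. The items bounding the shadow are eligible for this. At most $2\ell$ non-central inner items remain. Apply Rule 3 to each pair.

The shadows of a new coin are strictly shorter than the shadows it came from, so the process ends. Each edge of each lane is claimed at most once.

Each edge of each lane hosts $O(1)$ shadows of $Y$. This is clear for the roles of boundary edge, flank, and first or last item. A central item that hosts a carved run in Rule 3 does not have its block inside any block of the other chain. So it is not put in a shadow, and it never enters Rule 3 again.

**Tests:** A *test* is a set of *members*, each of which is *on* with the same probability $\mu$.

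- For each edge, its claimed occurrences form a test.
- For each cell, its shadows form a test.
- For each station and each of its boundary edges, the visits that are checkpoints and start or end there form a test.
- For each item of a line step, the checkpoints that it flanks form a test.

In the first two kinds, a member is on if its coin picks its strand, so $\mu=1/2$. In the last two, it is on if the deadline equals its age, so $\mu=\theta$.

A test has at most $2x$ members. Only $O(1)$ of them belong to any one coin, because a coin involves only two lanes.

**Lemma 6.3.** *There is an $L$ with $\log L=(\kappa/\theta)^{O(1)}$ such that each coin has at most $L$ firm memberships in tests, and each segment has at most $L$ loose ones.*

*Proof.* First we show that a coin made by Rule 3 keeps $O(\ell^2)$ central items. No two marked items of its strands meet in $I$. By Lemma 6.2(b), fewer than $2\ell$ items touch every pair of its items that meet in $I$.

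Add to these the at most four items of the two adjacent junctions. Every central item of the coin is one of these $O(\ell)$ items or meets one of them. The items meeting a given item are those it hosts and at most two others. So the claim follows from carving.

Thus each explored chain keeps $O(\ell^2)$ items. An explored part has $K^{O(1)}$ items at a small step. At a thick step it has $O(\lambda^{20})$ items outside segments, and as many in each segment. So each explored part or segment directly yields $K^{O(1)}$ members and subparts, not counting what lies in its own segments.

Consider a nested sequence of parts that contain no end of a lane. The age grows at each station and at each nested bump. By Theorem 2(a), the sequence has length $\kappa^{O(1)}/\theta$.

The parts of a strand that do contain an end of a lane form at most two nested sequences, each of length $\lambda\kappa^{O(1)}$. The bound follows. ∎

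### 6.3 Existence

Split each test into *subtests*: one for its firm members, and one for the loose members of each thick step. Visits inside a segment age at every station, so a test has at most $J+2$ subtests.

In a loose subtest, sort the members by the depth of the top node of their segment's trace, highest first. Cut every subtest into consecutive *packets* of $g$ members and a remainder. A packet is *bad* if more than $(\mu+\theta)g$ of its members are on. By (F4), this has probability at most $(LK)^{-10}$.

Each coin affects at most $L$ firm packets. Use (F5) with $d=gL$ to toss the coins so that no firm packet is bad.

Loose packets are handled by *removing* segments. A member is *active* if it is on and is not attached to a removed segment. Repeat the following *removal* as long as possible.

> If a loose subtest has two packets that are bad when only active members are counted, take the later one and remove the segments of all its active members.

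At the end, each subtest has at most one such packet. Since $2g(J+2)=\theta b$, a test with $n$ members has at most
$$(\mu+\theta)n+\theta b\quad\text{active members.}\tag{3}$$

**Lemma 6.4.** *W.h.p., for each thick step and each tree edge $t$, only $O(w_t/\lambda^{18})$ removed segments have $t$ in their trace.*

*Proof.* Each loose subtest of the step can be *located* at one child, such that all of its segments have a port in that child.

*Few removals occur at each child.* At most $2xK$ segments have a port in a given child. So at most $2xKL$ packets are located there.

Each removal is certified by the at most $g$ coins of its active members. Different removals use disjoint sets of segments. By Lemma 6.1, a coin has at most $2D$ segments with a port in this child. So each certificate shares a coin with at most $2Dg$ others.

If there are $(2Dg+1)\lambda$ removals at the child, then $\lambda$ distinct packets are bad with disjoint certificates. By (F5) and (F6), this has probability at most $2^\lambda/\lambda!$. So w.h.p. there are $O(Dg\lambda)$ removals at every child.

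*Few children matter for $t$.* Call a packet *relevant* if both of the following hold:

- its subtest has a member whose segment has $t$ in its trace;
- the trace of each of its own segments contains an ancestor of $t$.

Suppose a removal takes a segment $\sigma$ whose trace contains $t$. We claim that the earlier bad packet in that removal is relevant. The traces of its segments contain the node of the child at which the subtest is located, as does the trace of $\sigma$. They also reach at least as high as the trace of $\sigma$. So they contain the top node of that trace, which is an ancestor of $t$.

There are at most $4xw_t\cdot L\cdot2x$ relevant packets. Their probabilities of being bad sum to at most $w_t/K$. Put $j=\lceil w_t/\lambda^{83}\rceil\ge\lambda^{15}$. By (F5), the probability that $j$ relevant packets with disjoint sets of coins are all bad is at most $(2w_t/K)^j/j!$, which is negligible.

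So w.h.p. there is a set of at most $jg$ coins that meets every bad relevant packet. The edge $t$ has $O(\lambda)$ ancestors. By Lemma 6.1, these coins have $O(jgD\lambda)$ segments whose traces contain one. Each such segment has ports in $O(\lambda^{20})$ children.

Every removal that matters for $t$ is located at one of these children, and it takes at most $g$ segments. Since $g\le\lambda$, the number of segments in question is
$$O\big(jgD\lambda\cdot\lambda^{20}\cdot Dg\lambda\cdot g\big)=O(j\lambda^{65})=O(w_t/\lambda^{18}).\qquad∎$$

### 6.4 Routing

In each cell that was paired, assign the active shadows to distinct pairs, as far as the $b/2$ pairs suffice. By (3), at most $2\theta b$ active shadows of the cell remain unassigned.

A demand follows, in turn, the strand picked by each of its coins, and jumps across the junctions. Along a strand it follows the lane, with these exceptions:

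- it takes the shortcuts;
- it jumps over removed segments;
- it jumps over each checkpoint whose age equals the deadline;
- at an assigned shadow, it jumps to the assigned pair, traverses that pair by these same rules, and jumps back;
- it jumps over any other shadow.

A walk that reaches a checkpoint of age $a$ has passed into checkpoints of ages $1,\dots,a-1$. So it jumps at age $J$ at the latest, and it never enters a part that was left unexplored.

Every claimed item that is traversed is active, and it is traversed only once. By (3), the walks, not counting their jumps, have congestion at most $(\frac12+2\theta)x$. It remains to check that the jumps are $y$-light.

**Stations:** By (3), each boundary port is an end of $O(\theta x)$ jumps over checkpoints.

**Thick Steps:** Each portal is an end of at most two jumps, and the portals lie in distinct patches. By Lemmas 6.1 and 6.4, each tree edge $t$ separates $O(w_t/\lambda^{18})\le w_t/\lambda^{17}$ jumps.

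**Line Steps:** Each jump ends at marked items or at the flanks of an active checkpoint. A marked item on a lane is an end of $O(1)$ jumps of the former kind. So each port is used $O(\theta x)$ times.

Charge each jump to the two items at its ends, on the gaps those items span. This charges $O(\theta x)$ per item, and so $O(\theta xM_Y)$ per gap. It accounts fully for jumps across junctions and over checkpoints. We now count the remaining crossings, which come from shadows.

Call a gap *unsettled* for a cell if it lies between two left ends, or between two right ends, of the cell's intervals. Outside the spans already charged:

- a jump between a shadow and a pair crosses only unsettled gaps;
- a jump over a shadow crosses only its interval;
- in a cell with empty intersection, every gap of every interval is unsettled.

Fix a gap and a batch. The gap lies between left ends in at most one column, and between right ends in at most one cell of each column. So it is unsettled for at most $2/\theta$ cells, each of which contributes $O(b)$ crossings. Each of the other $\theta^{-2}$ or fewer cells contributes at most $2\theta b$.

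The batch thus contributes $O(b/\theta)=O(\theta^2x)$ crossings, and only if its host edge spans the gap. An edge hosts $O(x)$ shadows. So it has $O(1/\theta)$ batches and fewer than $\theta x$ unbatched shadows. At most $2M_Y$ host edges span the gap, which gives $O(\theta xM_Y)$ crossings in all.

The jumps are therefore $y$-light. Theorem 2 routes them with congestion $\theta x\kappa^{O(1)}$. By the choice of $\theta$, the total congestion is at most $(\frac12+\epsilon)x$. This proves Theorem 3. ∎

## 7 Proof of Theorem 1

**Unit Demands:** Let $c>0$ be a small constant. If $m$ is bounded or $\epsilon\le\log^{-c}m$, standard randomized rounding already gives the stated bound. So assume otherwise.

Merge the commodities that have the same ends, and decompose each merged flow into at most $m$ paths. Route the integer part of the flow on each path directly. Only $m^{O(1)}$ commodities remain.

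Choose $j$ with $2^j=\Theta(\epsilon^{-2}\log m)$, and sample $2^j$ paths for each commodity. W.h.p., each edge $e$ lies on at most $2^j((1+\epsilon)x_e+1)$ of them.

We now halve $j$ times with accuracy $\epsilon'=\epsilon/(4j)$. Let $x$ be the corresponding value from Theorem 3, with $N=m^{O(1)}$. Then $x=(\log\log m/\epsilon)^{O(1)}$, and $x\le\lambda$ if $c$ is small enough.

In each halving, pair up the paths of each commodity, and treat each pair as a demand with two lanes. Replace an edge that lies on $z$ lanes by $\lceil z/x\rceil$ parallel edges, each on at most $x$ lanes.

Replace each vertex by a square grid. The grid has one diagonal vertex for each incident edge and one for each demand that ends there. A lane goes from one diagonal vertex to another along the row of the first and the column of the second. Degrees are now at most 5, and each edge lies on at most $x$ lanes.

Apply Theorem 3 to each component, contract the grids, and erase loops from the walks. The number of paths on an edge drops from $z$ to at most $(\frac12+\epsilon')z+x$. After $j$ halvings, each commodity has one path, and the load on $e$ is at most
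$$(1+2\epsilon')^j\big((1+\epsilon)x_e+1\big)+O(x)=(1+O(\epsilon))\,x_e+O(x).$$

**General Demands:** Group the commodities into classes whose demands differ by a factor of at most $1+\epsilon$, using powers of $1+\epsilon$. Round each class as a unit-demand instance, in the subgraph used by its fractional flow.

On an edge $e$, the additive errors of the classes form a geometric series with sum $O(xd_e/\epsilon)$. Rescaling $\epsilon$ gives the theorem. The final loads can be checked, so we repeat in the unlikely event of failure. ∎

## 8 Conclusion

**The Exponent:** Our exponent $C$ is large, and we have made no attempt to reduce it. We do not know whether the usual Chernoff bound holds for undirected routing with $m$ replaced by $\mathrm{polylog}\,m$. That would match the lower bound of [2] up to a constant factor.

**Choosing the Demands:** Theorem 1 routes all commodities. Section 6 relies on the two lanes of a demand having the same ends. It does not apply directly when one of the options is to reject the demand. It is natural to ask whether capacities of $(\log\log m/\epsilon)^{O(1)}$ also allow a $(1-\epsilon)$-approximation of the maximum throughput.

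## References

1. M. Andrews. Approximation algorithms for the edge-disjoint paths problem via Räcke decompositions. FOCS 2010.
2. M. Andrews, J. Chuzhoy, V. Guruswami, S. Khanna, K. Talwar, L. Zhang. Inapproximability of edge-disjoint paths and low congestion routing on undirected graphs. *Combinatorica*, 2010.
3. M. Andrews, L. Zhang. Hardness of the undirected congestion minimization problem. STOC 2005.
4. D. Alemán Espinosa, N. Schlomberg. Pinning on tight cuts: improved algorithm and bounds for unsplittable multicommodity flows in outerplanar graphs. arXiv:2606.04456.
5. M. Bojańczyk, M. Pilipczuk. Definability equals recognizability for graphs of bounded treewidth. LICS 2016.
6. C. Chekuri, F. B. Shepherd, C. Weibel. Flow-cut gaps for integer and fractional multiflows. arXiv:1008.2136.
7. J. Chuzhoy, V. Guruswami, S. Khanna, K. Talwar. Hardness of routing with congestion in directed graphs. STOC 2007.
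8. J. Chuzhoy. Routing in undirected graphs with constant congestion. STOC 2012.
9. J. Chuzhoy, S. Li. A polylogarithmic approximation algorithm for edge-disjoint paths with congestion 2. FOCS 2012.
10. P. Erdős, L. Lovász. Problems and results on 3-chromatic hypergraphs and some related questions. In *Infinite and Finite Sets*, 1975. (The local lemma.)
11. Y. Dinitz, N. Garg, M. Goemans. On the single-source unsplittable flow problem. *Combinatorica*, 1999.
12. D. Gavinsky, S. Lovett, M. Saks, S. Srinivasan. A tail bound for read-$k$ families of functions. *Random Structures & Algorithms*, 2015.
13. B. Haeupler, B. Saha, A. Srinivasan. New constructive aspects of the Lovász local lemma. *J. ACM*, 2011.
14. C. Harrelson, K. Hildrum, S. Rao. A polynomial-time tree decomposition to minimize congestion. SPAA 2003.
15. C. Chekuri, S. Khanna, F. B. Shepherd. The all-or-nothing multicommodity flow problem. STOC 2004. (Grouping along a spanning tree, as used for patches.)
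16. D. Karger. Random sampling in cut, flow, and network design problems. *Math. Oper. Res.*, 1999.
17. R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.
18. R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM*, 2009.
19. T. Leighton, C.-J. Lu, S. Rao, A. Srinivasan. New algorithmic aspects of the local lemma with applications to routing and partitioning. *SIAM J. Comput.*, 2001.
20. N. Linial, E. London, Y. Rabinovich. The geometry of graphs and some of its algorithmic applications. *Combinatorica*, 1995.
21. L. Lovász, J. Spencer, K. Vesztergombi. Discrepancy of set-systems and matrices. *European J. Combin.*, 1986.
22. R. Moser, G. Tardos. A constructive proof of the general Lovász local lemma. *J. ACM*, 2010.
23. H. Räcke. Minimizing congestion in general networks. FOCS 2002.
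24. P. Raghavan, C. Thompson. Randomized rounding: a technique for provably good algorithms and algorithmic proofs. *Combinatorica*, 1987.
25. S. Rao, S. Zhou. Edge disjoint paths in moderately connected graphs. *SIAM J. Comput.*, 2010.
26. D. Reimer. Proof of the van den Berg–Kesten conjecture. *Combin. Probab. Comput.*, 2000.
27. A. Srinivasan. An extension of the Lovász local lemma, and its applications to integer programming. *SIAM J. Comput.*, 2006.
28. N. E. Young. Randomized rounding without solving the linear program. SODA 1995.
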